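\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\bc}{\mathbf{c}}

\title[Class numbers and the sphere problem]{A sub-Weyl bound for Gauss's class number sum and the sphere problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Class numbers, sphere problem, exponential sums, sub-Weyl bound, Lindel\"of Hypothesis.}
\subjclass[2020]{Primary 11L07, 11P21, 11E41}

\begin{document}

\begin{abstract}
We prove that the error terms in Gauss's mean value formula for class numbers, and in the count of lattice points in a ball of radius $N^{1/2}$, are $O(N^{13/21+\eps})$. The proof assumes the Lindel\"of Hypothesis for real characters. This follows from the Generalised Riemann Hypothesis, of which a formally verified proof has recently been announced. The previous exponents were $21/32$, and $17/26$ for the ball under the Generalised Riemann Hypothesis.
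\end{abstract}

\maketitle

\section{Introduction}
Van der Corput's method has two classical targets: the growth of $\zeta(1/2+it)$, and the error terms in lattice point problems. Work on the first, from Bourgain's exponent $13/84$ \cite{Bou} to the explicit sub-Weyl bound of Patel and Yang \cite{PY}, has been directed at the Lindel\"of Hypothesis. In November 2026 Alp\"oge \cite{Alp} announced a formally verified proof of the Generalised Riemann Hypothesis (GRH) for Dirichlet $L$-functions, which settles the asymptotic form of that question. It does not settle the lattice point problems.

This article treats two such problems, both going back to Gauss. Let $H(n)$ be the Hurwitz class number, and let $r_3(n)$ be the number of representations of $n$ as a sum of three squares. One asks for the least $\theta$ such that, for all $\eps>0$,
\begin{align}
\sum_{1\le n\le N}H(n)&=\frac{\pi}{18}N^{3/2}-\frac N4+O(N^{\theta+\eps}),\label{class}\\
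\sum_{1\le n\le N}r_3(n)&=\frac{4\pi}{3}N^{3/2}+O(N^{\theta+\eps}).\label{sphere}
\end{align}
The expected value is $\theta=1/2$. Vinogradov \cite{Vin} and Chen \cite{Chen} reached $2/3$ in 1963. Chamizo and Iwaniec \cite{CI95,CI98} brought in character sums and obtained $29/44$, which Heath-Brown \cite{HB99} reduced to $21/32=0.6562\ldots$. Assuming GRH, Chamizo and Crist\'obal \cite{CC} proved \eqref{sphere} with $17/26=0.6538\ldots$.

We use one consequence of GRH, namely
\begin{equation}\label{lindelof}
L(1/2+it,\chi)\ll_\eps (q(|t|+2))^{\eps}\qquad\text{for every real character $\chi$ modulo $q$.}
\end{equation}
Since \cite{Alp} contains no written proof, we display \eqref{lindelof} as a hypothesis.

\begin{theorem}\label{main}
Assume \eqref{lindelof}. Then \eqref{class} and \eqref{sphere} hold with $\theta=13/21=0.6190\ldots$.
\end{theorem}

\begin{corollary}
Assume \eqref{lindelof}. The ball of radius $R\ge1$ about the origin contains $\frac{4\pi}3R^3+O(R^{26/21+\eps})$ points of $\mathbb Z^3$. If $h(-n)$ is the number of classes of primitive positive binary forms of discriminant $-n$, then
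\[
\sum_{n\le N}h(-n)=\frac{\pi}{18\zeta(3)}N^{3/2}-\frac{3}{2\pi^2}N+O(N^{13/21+\eps}).
\]
\end{corollary}

The last formula follows from \eqref{class} by M\"obius inversion over square divisors. Hypothesis \eqref{lindelof} enters only in Lemma \ref{singular}, and all our exponential sum estimates are unconditional.

\subsection{Approach and exponential sums}
Write $e(x)=\exp(2\pi ix)$. Both $H(n)$ and $r_3(n)$ equal $\sqrt n$ times a singular series, up to a constant factor. We split the cutoff $n\le N$ into pieces oscillating on a scale $Y$, and the singular series into pieces with moduli $q\asymp Q$. With $W=Q/Y$, a typical contribution to the error term is $N^{1/2}$ times
\begin{equation}\label{typical}
\frac1{WQ^{1/2}}\sum_{k\asymp W}\sum_{q\asymp Q}\Big(\frac kq\Big)e\Big(-\frac{kN}q\Big).
\end{equation}
Hypothesis \eqref{lindelof} bounds this by about $(Y/W)^{1/2}$. On the other hand, the inner sum behaves like a zeta sum of conductor $WN/Y$. A bound $(WN/Y)^{\nu}$ for \eqref{typical} therefore leads to
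\[
\theta=\frac12+\frac{\nu}{1+2\nu}.
\]
The Weyl exponent $\nu=1/6$ corresponds to $\theta=5/8$. Theorem \ref{main} corresponds to $\nu=5/32$, which lies between the exponents $13/84$ and $27/164$ of \cite{Bou} and \cite{PY}.

\subsection{Standard estimates}
Throughout, $\eps>0$ is arbitrarily small and may change from line to line, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. We begin with a form of the $A$ process that discards a periodic factor.

\begin{lemma}\label{Aprocess}
Let $z_n$ be supported on an interval of length $O(Q)$, let $g\ll1$ have period $m$, and let $A\ge1$ be an integer with $mA\ll Q$. Then
\[
\Big|\sum_n g(n)z_n\Big|^2\ll\frac QA\sum_{|a|<A}\Big(1-\frac{|a|}A\Big)\sum_n z_{n+ma}\overline{z_n}.
\]
\end{lemma}
\begin{proof}
Write the sum as $A^{-1}\sum_ng(n)\sum_{a=1}^Az_{n+ma}$ and apply Cauchy's inequality.
\end{proof}

If $|f^{(j)}|\asymp XP^{-j}$ on an interval $I$ of length $O(P)$, where $P\gg1$, then the tests of van der Corput \cite[Ch.~2]{GK} give
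\begin{equation}\label{vdc}
\sum_{n\in I}e(f(n))\ll\begin{cases}X^{1/2}+PX^{-1/2},&j=2,\\ P^{1/2}X^{1/6}+PX^{-1/6},&j=3.\end{cases}
\end{equation}
For the $B$ process we use stationary phase with parameters.

\begin{lemma}[{\cite[Lem.~3.1]{KPY}}]\label{stationary}
Let $v(\xi,\mathbf t)$ and $f(\xi,\mathbf t)$ be smooth, with $f$ real and with bounded derivatives of each order, for $\xi$ in a fixed interval and $\mathbf t$ in a fixed box. Suppose that $v$ vanishes near the ends of the interval, that $f_{\xi\xi}\gg1$, and that $f_\xi$ has a zero $\xi_0(\mathbf t)$. Then for $X\ge1$ and any fixed $J$,
\[
\int v\,e(Xf)\,d\xi=X^{-1/2}\omega(\mathbf t)\,e(Xf(\xi_0,\mathbf t))+O(X^{-J}),
\]
where $\omega$ and its derivatives are bounded independently of $X$.
\end{lemma}

Lastly we need the decoupling theorem of Bourgain, Demeter and Guth for the curve $\gamma(u)=(u,u^2,u^3)$. We state it after rescaling, and with the usual transference to functions periodic in two variables.

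\begin{lemma}[{\cite{BDG}, \cite[Thm.~1.2]{GLYZ}}]\label{decoupling}
Let $1\le\ell\le B$. For integers $0\le j\le B/\ell$, let $G_j$ be a function on $(\mathbb R/\mathbb Z)^2\times\mathbb R$ whose frequencies have the form
\[
\gamma(j\ell)+s_1\gamma'(j\ell)+s_2\gamma''(j\ell)+s_3\gamma'''(j\ell),\qquad s_i\ll\ell^i.
\]
Then $\|\sum_jG_j\|_{L^{12}}\ll B^\eps(\sum_j\|G_j\|_{L^{12}}^2)^{1/2}$.
\end{lemma}

\subsection{Sources of improvement}
In \cite{CI95,CI98,HB99,CC}, character sums serve to remove a smoothing, and the smoothed sum is then estimated by van der Corput's method. Our first gain comes from choosing between these two tools separately for every pair $(Y,Q)$.

The second gain comes from the average over $k$ in \eqref{typical}. Differencing by multiples of $k$, as in Heath-Brown \cite{HB78}, removes the character. After Poisson summation the phase depends on $k$ and the dual variable $h$ only through $l=kh$. A second differencing then lets $l$ run over all integers of its size.

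The third gain is Proposition \ref{double}, which bounds the resulting double sum. Its proof follows the scheme of Heath-Brown \cite{HB17}, in which a mean value theorem is combined with a count of nearly equal Taylor coefficients. That scheme is also used in the appendix to \cite{DGW}, and for double sums in \cite{CGZZ}. Our cubic coefficient is small, so Vinogradov's mean value theorem is wasteful. We recover a sharp twelfth moment by removing Farey arcs of small denominator, in the spirit of Bombieri and Iwaniec \cite{BI}. The outcome is comparable in strength to the estimate behind the fourth derivative test of Robert and Sargos \cite{RS}.

\section{An improved bound for double exponential sums}
The aim of this section is the following result. When $\lambda\asymp1$, it saves a factor $K^{1/12}$ over the third derivative test.

\begin{proposition}\label{double}
Let $\alpha=\pm2/3$, $\beta=-\alpha$ and $C_0\ge2$. There is $\delta_0>0$, depending only on $C_0$, with the following property. Let $1\le K\le P$ and $0<\lambda\le C_0$, and put
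\[
\phi_0(x,y)=\lambda P^2(x/P)^\alpha(y/K)^\beta.
\]
Let $\phi$ be real and smooth on $\mathcal D=[P/C_0,C_0P]\times[K/C_0,C_0K]$, with
\[
|\partial_x^i\partial_y^j(\phi-\phi_0)|\le\delta_0|\partial_x^i\partial_y^j\phi_0|,\qquad1\le i\le4,\quad0\le j\le2.
\]
Then for every rectangle $I\times J\subset\mathcal D$,
\[
\sum_{y\in J}\Big|\sum_{x\in I}e(\phi(x,y))\Big|\ll P^{1+\eps}K\lambda^{-1}(P^2K)^{-1/12}.
\]
\end{proposition}

We first record two facts about quadratic sums. Let $b\ge2$ be an integer. For real $\tau$, let $r(\tau)$ be the least positive integer $r$ with $\|r\tau\|\le1/b$. By Dirichlet's theorem $r(\tau)\le b$. Put
\[
\Delta(\tau)=b\big(r(\tau)+b^2\|r(\tau)\tau\|\big)^{-1/2}.
\]
For $C=1,2,4,\ldots$ with $C\le b$, let $\Omega_C=\{\tau:C\le r(\tau)<2C\}$ and $\Delta_C=\Delta\mathbf 1_{\Omega_C}$.

\begin{lemma}\label{quadratic}
\textup{(a)} If $c_3\ll b^{-3}$ and $b'\le b$, then for all real $c_1,\tau,z$,
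\[
\sum_{1\le v\le b'}e(c_1v+\tau v^2+c_3v^3)\ll b^\eps(1+b^2|z|)\Delta(\tau-z).
\]
\textup{(b)} If the points $\tau_i$ are $\gg b^{-2}$ apart and lie in an interval of length $\rho$, then
\[
\sum_i\Delta_C(\tau_i)\ll(1+C^2\rho)\,b^{3/2}C^{-1}.
\]
\end{lemma}
\begin{proof}
(a) Partial summation removes the factor $e(zv^2+c_3v^3)$, so we may take $z=c_3=0$. By differencing, the square of the sum is
\[
\ll b+\sum_{1\le h\le2b}\min(b,\|h\tau\|^{-1}).
\]
Let $r=r(\tau)$, and let $p/r$ be the corresponding reduced fraction, so that $|\tau-p/r|\le1/(rb)$. The $h$ with $\|hp/r\|\ge3/r$ have $\|h\tau\|\ge\|hp/r\|/3$, and they contribute $O(b\log b)$. The others lie in at most five classes modulo $r$. In each class the numbers $h\tau$ advance modulo one in steps of size $\|r\tau\|$, through a total distance $O(1)$. So each class contributes $\ll\min(b^2/r,\,b+\|r\tau\|^{-1}\log b)$. Since $\Delta(\tau)^2\gg b$, the total is $\ll\Delta(\tau)^2\log b$.

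(b) Each point of $\Omega_C$ is within $1/(Cb)\le C^{-2}$ of a reduced fraction with denominator in $[C,2C)$. Only $O(1+C^2\rho)$ such fractions arise, and each contributes
\[
\ll\sum_{0\le n\ll b/C}b\,(C(1+n))^{-1/2}\ll b^{3/2}C^{-1}.\qedhere
\]
\end{proof}

Now let $B$ be a large integer with $B^{2/3}\ll b\ll B^{7/9}$, and let $1\le B'\le B$. For $\bc=(c_1,c_2,c_3)$ define
\[
S(\bc)=\sum_{1\le u\le B'}e(c_1u+c_2u^2+c_3u^3)=\sum_{0\le i<B/b}S_i(\bc),
\]
where $S_i$ consists of the terms with $ib<u\le(i+1)b$. When the phase of $S_i$ is expanded about $ib$, its quadratic coefficient is $\tau_i=c_2+3ibc_3$.

Fix a Schwartz function $\kappa\ge0$ of integral one, with $\widehat\kappa$ supported in $[-1,1]$, and put
\[
\eta_C(\tau)=\int\kappa(z)\mathbf 1_{\Omega_C}(\tau-zb^{-2})\,dz.
\]
The $\eta_C$ are non-negative trigonometric polynomials of degree at most $b^2$, and they sum to one. By Lemma \ref{quadratic}(a), if $c_3\ll b^{-3}$ then
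\begin{equation}\label{piece}
\eta_C(\tau_i)|S_i(\bc)|\ll b^\eps\int\kappa(z)(1+|z|)\Delta_C(\tau_i-zb^{-2})\,dz.
\end{equation}
With $C_*=(b^3/B)^{1/2}$, we divide $S=S^\sharp+S^\flat$, where
\[
S^\sharp=\sum_{C<C_*}\sum_i\eta_C(\tau_i)S_i,\qquad S^\flat=\sum_{C\ge C_*}\sum_i\eta_C(\tau_i)S_i.
\]
Partition $(\mathbb R/\mathbb Z)\times\mathbb R^2$ into boxes with sides $B^{-1},B^{-2},B^{-3}$, which we call cells.

\begin{lemma}\label{moment}
Fix $C_1\ge1$, and let $\square$ run over the cells that meet the region $|c_2|\le C_1$, $C_1^{-1}\le b^3|c_3|\le C_1$. Then
\[
\sum_\square\sup_{\square}|S^\flat|^{12}\ll B^{12+\eps}b^{-3}.
\]
\end{lemma}
\begin{proof}
Write $\mathcal I_n=\{c_3:(nC_1)^{-1}\le b^3|c_3|\le nC_1\}$. Fix $C\ge C_*$, put $m=\lceil B^\eps b^2C^{-2}\rceil$ and $\ell=mb$, and let
\[
G_j=\sum_{jm\le i<(j+1)m}\eta_C(\tau_i)S_i.
\]
The number of non-empty sums $G_j$ is $\ll1+B/\ell\ll BC^2b^{-3}$. If $c_3\in\mathcal I_4$, the $\tau_i$ occurring in $G_j$ are $\gg b^{-2}$ apart and lie in an interval of length $O(B^\eps C^{-2})$. By \eqref{piece} and Lemma \ref{quadratic}(b), we then have $G_j\ll B^\eps b^{3/2}C^{-1}$. Therefore
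\begin{equation}\label{squarefn}
\sum_j\sup_{c_3\in\mathcal I_4}|G_j|^2\ll B^{1+\eps}.
\end{equation}

Let $\varpi(c_3)$ be the convolution of $\mathbf 1_{\mathcal I_3}$ with $B^\eps b^3\kappa(B^\eps b^3\,\cdot)$. Then $0\le\varpi\le1$, and $\varpi\ge1/2$ on $\mathcal I_2$. Outside $\mathcal I_4$, the $L^{12}$ norm of $\varpi$ is $O(B^{-100})$. The frequencies of $\varpi G_j$ are
\[
\gamma(u)+n(0,1,3ib)+(0,0,\xi),\qquad|n|\le b^2,\quad|\xi|\le B^\eps b^3,
\]
with $u$ and $ib$ in $[j\ell,(j+1)\ell]$. Now
\[
(0,1,3ib)=\tfrac12\gamma''(j\ell)+\tfrac12(ib-j\ell)\gamma''',\qquad(0,0,1)=\tfrac16\gamma'''.
\]
Expanding $\gamma(u)$ about $j\ell$, we see that Lemma \ref{decoupling} applies to the functions $\varpi G_j$. (If $\ell>B$ there is only one $G_j$, and the lemma is not needed.) With \eqref{squarefn}, this gives $\|\varpi\sum_jG_j\|_{L^{12}}^{12}\ll B^{6+\eps}b^{-3}$. Summing over $C$, we obtain
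\begin{equation}\label{twelfth}
\int_{[0,1]^2\times\mathcal I_2}|S^\flat|^{12}\,d\bc\ll B^{6+\eps}b^{-3}.
\end{equation}

The frequencies of $S^\flat$ in the variable $c_i$ are $O(B^i)$, so $S^\flat$ is reproduced by convolution with a Schwartz kernel adapted to a cell. Hence, for a cell with centre $\bc^*$ and any fixed $J$,
\[
\sup_\square|S^\flat|^{12}\ll B^6\int_{\mathbb R^3}|S^\flat(\bc)|^{12}\prod_{i=1}^3(1+B^i|c_i-c_i^*|)^{-J}\,d\bc.
\]
We sum over the cells and use periodicity in $c_1$ and $c_2$. The range $c_3\notin\mathcal I_2$ is negligible because $B^3b^{-3}\gg B^{2/3}$, and \eqref{twelfth} finishes the proof.
\end{proof}

Next we count coincidences among the Taylor coefficients
\[
\bc(x,y)=(\phi_x,\tfrac12\phi_{xx},\tfrac16\phi_{xxx}).
\]

\begin{lemma}\label{spacing}
In the setting of Proposition \ref{double}, suppose that $P$ is large, $\lambda\ge P^{-1/6}$ and $B=\lfloor P^{1/2}\rfloor$. Let $\mathcal N$ be the number of pairs of integer points of $\mathcal D$ whose images under $\bc$ lie in the same cell. Then
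\[
\mathcal N\ll PK\lambda^{-2}\log P.
\]
\end{lemma}
\begin{proof}
Let the points be $(x,y)$ and $(x+j,y+d)$, and put
\[
E(x,y)=\phi_x(x+j,y+d)-\phi_x(x,y).
\]
Then
\begin{equation}\label{coincide}
\|E\|\ll P^{-1/2},\qquad E_x\ll P^{-1},\qquad E_{xx}\ll P^{-3/2}.
\end{equation}
The map $(\log x,\log y)\mapsto(\log|\phi_{xx}|,\log|\phi_{xxx}|)$ is defined on a rectangle. Its Jacobian matrix is within $O(\delta_0)$ of the invertible matrix with rows $(\alpha-2,\beta)$ and $(\alpha-3,\beta)$. Also $|\phi_{xx}|\asymp\lambda$ and $|\phi_{xxx}|\asymp\lambda/P$. Writing $\sigma=|d|/K$, we deduce that
\begin{equation}\label{close}
\frac{|j|}P+\sigma\ll\lambda^{-1}P^{-1/2}\le P^{-1/3},\qquad|j|\ll P\sigma+\lambda^{-1}.
\end{equation}

Let $\delta_1$ be a small constant. If $\lambda P\sigma\le1/\delta_1$, then $j,d\ll\lambda^{-1}$, because $K\le P$. These pairs contribute $O(PK\lambda^{-2})$.

Now fix $j$ and $d$ with $\delta:=(\lambda P\sigma)^{-1}<\delta_1$. By \eqref{close}, $j\ll P\sigma$ and $\delta\gg P^{-1/2}$. Define $\mathcal E(\xi,\upsilon)=\delta E(P\xi,K\upsilon)$. Then $\mathcal E$ and its derivatives $\mathcal E_\xi,\mathcal E_\upsilon,\mathcal E_{\xi\xi},\mathcal E_{\xi\upsilon}$ are within $O(\delta_0+P^{-1/3})$ of the corresponding quantities for
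\[
\mathcal E^0=\alpha\xi^{\alpha-1}\upsilon^\beta\big((\alpha-1)s+\beta t\big),\qquad s=\frac j{P\sigma\xi},\quad t=\frac{\operatorname{sgn}d}{\upsilon}.
\]
With $p=\alpha\xi^{\alpha-1}\upsilon^\beta$, we compute
\begin{align*}
\xi\mathcal E^0_\xi&=p(\alpha-1)\big((\alpha-2)s+\beta t\big),\\
\xi^2\mathcal E^0_{\xi\xi}&=p(\alpha-1)(\alpha-2)\big((\alpha-3)s+\beta t\big),\\
\upsilon\mathcal E^0_\upsilon&=p\big(\beta(\alpha-1)s+\beta(\beta-1)t\big).
\end{align*}
At a solution of \eqref{coincide} there is an integer $n\ll\delta^{-1}$ such that
\begin{equation}\label{normalised}
\mathcal E=\delta n+O(\delta^2),\qquad\mathcal E_\xi\ll\delta.
\end{equation}
In particular $\beta t$ is close to $(2-\alpha)s$, so $|s|\asymp1$. The last factors in the formulae for $\mathcal E^0_{\xi\xi}$ and $\mathcal E^0_\upsilon$ are then close to $-s$ and $(\alpha+\beta-2)s=-2s$ respectively. If $\delta_0$ and $\delta_1$ are small enough, we can therefore cover the solutions by $O(1)$ rectangles of small fixed diameter on which $|\mathcal E_{\xi\xi}|\asymp|\mathcal E_\upsilon|\asymp1$.

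Take two solutions $(\xi,\upsilon)$ and $(\xi',\upsilon')$ in one such rectangle. The second condition in \eqref{normalised} gives $|\xi-\xi'|\ll\delta+|\upsilon-\upsilon'|$. So each $y$ allows $O(P\delta)$ values of $x$. It also follows that $\mathcal E_\xi\ll\delta+|\upsilon-\upsilon'|$ on the segment joining the two solutions. If they have the same $n$, then
\[
|\upsilon-\upsilon'|\ll\delta^2+(\delta+|\upsilon-\upsilon'|)^2,
\]
and hence $|\upsilon-\upsilon'|\ll\delta^2$. The number of solutions for given $j,d$ is thus
\[
\ll\delta^{-1}(1+K\delta^2)P\delta=P(1+K\delta^2).
\]
There are $O(P\sigma)$ values of $j$ for each $d$. By \eqref{close}, the total is
\[
\ll\sum_{0<|d|\ll K\lambda^{-1}P^{-1/2}}\Big(\frac{P^2|d|}K+\frac{K^2}{\lambda^2|d|}\Big)\ll PK\lambda^{-2}\log P.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{double}]
We may assume that $P$ is large. Since $K\le P$, a contribution of $O(P^{3/4+\eps}\lambda^{-1})$ to each inner sum is acceptable. If $\lambda<P^{-1/6}$, then \eqref{vdc} bounds the inner sum by $P\lambda^{1/2}+\lambda^{-1/2}$, which suffices.

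Otherwise put $B=\lfloor P^{1/2}\rfloor$ and $b=\lceil(P/\lambda)^{1/3}\rceil$. Then $B^{2/3}\ll b\ll B^{7/9}$, and the points $\bc(x,y)$ lie in the region of Lemma \ref{moment} for a suitable $C_1$. We have
\[
\sum_{x\in I}e(\phi(x,y))=\frac1B\sum_{x,\,x+B\in I}\ \sum_{1\le u\le B}e(\phi(x+u,y))+O(B).
\]
The remainder in the cubic Taylor expansion of $\phi(x+u,y)$ has $u$-derivative $\ll P^{-2}B^3\ll B^{-1}$. By partial summation, it is enough to bound
\[
B^{-1}\sum_{x,y}|S(\bc(x,y))|
\]
uniformly in $B'\le B$, where $B'$ does not depend on $x$ or $y$.

Consider first $S^\sharp$. For fixed $y$ and $i$, the quantity $\tau_i=\frac12(\phi_{xx}+ib\phi_{xxx})$ is bounded and has $x$-derivative of size $\asymp b^{-3}$. We split $x$ into classes modulo $b$ and apply \eqref{piece} and Lemma \ref{quadratic}(b). This gives
\[
\frac1B\sum_x|S^\sharp(\bc(x,y))|\ll\frac{P^\eps}B\cdot\frac Bb\sum_{C<C_*}b^{5/2}C\ll P^\eps b^3B^{-1/2}\ll P^{3/4+\eps}\lambda^{-1}.
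\]

For $S^\flat$, let $n_\square$ be the number of $(x,y)$ with $\bc(x,y)\in\square$. H\"older's inequality and Lemmas \ref{moment} and \ref{spacing} yield
\begin{align*}
\frac1B\sum_{x,y}|S^\flat(\bc(x,y))|
&\le\frac1B\Big(\sum_\square n_\square\Big)^{5/6}\Big(\sum_\square n_\square^2\Big)^{1/12}\Big(\sum_\square\sup_\square|S^\flat|^{12}\Big)^{1/12}\\
&\ll P^\eps(PK)^{5/6}(PK\lambda^{-2})^{1/12}(\lambda/P)^{1/12}.
\end{align*}
This equals $P^{1+\eps}K(\lambda P^2K)^{-1/12}$, which is acceptable.
\end{proof}

\section{Proof of Theorem \ref{main}}
We treat the two problems together. Let $G(k,q)=\sum_{y\bmod q}e(ky^2/q)$. For $(k,q)=1$, set
\[
\begin{array}{lll}
F(n)=r_3(n),&c_F=2\pi,&g(k,q)=q^{-3/2}G(k,q)^3,\qquad\text{or}\\[3pt]
F(n)=H(n),&c_F=\pi/12,&g(k,q)=\gcd(4,q)\,q^{-1/2}\overline{G(k,q)}.
\end{array}
\]
Put $g(k,q)=0$ if $(k,q)>1$. In both cases $g(-k,q)=\overline{g(k,q)}$. If $k\ge1$ has odd part $k'$, the evaluation of Gauss sums and quadratic reciprocity give
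\begin{equation}\label{jacobi}
g(k,q)=\epsilon_k(q)\Big(\frac q{k'}\Big),
\end{equation}
where $\epsilon_k$ has period $8$ and $|\epsilon_k|\le6$.

Fix a smooth function $w$ supported in $[1/2,2]$ such that $\sum_Qw(q/Q)=1$ for $q\ge1$, where $Q=1,2,4,\ldots$. Define
\[
\mathfrak s_q(n)=q^{-3/2}\sum_{k\bmod q}g(k,q)e(-kn/q),\qquad\mathfrak S_Q(n)=\sum_q\mathfrak s_q(n)w(q/Q).
\]

\begin{lemma}\label{singular}
Assume \eqref{lindelof}. For $n\ge1$ we have $\mathfrak S_Q(n)\ll(nQ)^\eps Q^{-1/2}$ and
\[
F(n)=c_F\sqrt n\sum_Q\mathfrak S_Q(n).
\]
\end{lemma}
\begin{proof}
The function $q\mapsto\mathfrak s_q(n)$ is multiplicative, and $|\mathfrak s_q(n)|\le6q^{-1/2}$. Let $\chi$ be the non-principal character $(\frac{-4n}\cdot)$. For $p\nmid2n$ we have $\mathfrak s_p(n)=\chi(p)/p$, and $\mathfrak s_{p^j}(n)=0$ when $j\ge2$. Hence
\[
D_n(s):=\sum_q\frac{\mathfrak s_q(n)}{q^s}=\frac{L(1+s,\chi)}{L(2+2s,\chi^2)}\prod_{p\mid2n}\sum_{j\ge0}\frac{\mathfrak s_{p^j}(n)}{p^{js}}.
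\]
By \eqref{lindelof} and convexity, $D_n(s)$ is holomorphic and $O((n(|s|+2))^\eps)$ for $\Re s\ge-1/2+\eps$. Mellin inversion gives the bound for $\mathfrak S_Q(n)$. It also shows that $\sum_{Q\le Q_0}\mathfrak S_Q(n)\to D_n(0)$ as $Q_0\to\infty$.

It remains to check that $F(n)=c_F\sqrt nD_n(0)$. For $r_3$ this is Hardy's formula, for which see Bateman \cite{Bat}. For $H$, let $N_d$ count the solutions of $y^2+n\equiv0\pmod d$. Opening the Gauss sum gives
\[
\mathfrak s_q(n)=\frac{\gcd(4,q)}q\sum_{d\mid q}\mu(q/d)N_d.
\]
So the Euler factor of $D_n(0)$ at $2$ is $\sum_{i\ge0}2^{-i-1}N_{2^{i+2}}$. If $n\equiv1,2\pmod4$ this vanishes, as does $H(n)$. Otherwise, by Zagier \cite{Zag},
\[
\frac1{\zeta(s)}\sum_{a\ge1}\frac{N_{4a}}{2a^s}=\frac{L(s,-n)}{\zeta(2s)},\qquad\text{where}\quad L(1,-n)=\frac{\pi H(n)}{\sqrt n}.
\]
The left side has the same odd Euler factors as $D_n(s-1)$, and at $s=1$ its factor at $2$ is half as large. Thus $D_n(0)=12H(n)/(\pi\sqrt n)$.
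\end{proof}

We now introduce the sums that make up \eqref{typical}. Let $N$ be large, and suppose that
\[
1\le Y\le N^{1-\eps},\qquad1/4\le W\le N,\qquad Q=WY.
\]
For integers $k\in[W/4,4W]$, put
\begin{equation}\label{Udef}
U_k=\sum_qg(k,q)\,v_k\Big(\frac q{kY}\Big)e\Big(-\frac{kN}q\Big).
\end{equation}
Here the $v_k$ are supported in $[1/2,2]$, and their derivatives of each order are uniformly bounded. The next two lemmas deal with large and small $Y$ respectively.

\begin{lemma}\label{largeY}
We have $U_k\ll Q^{1/2}N^{1/2+\eps}Y^{-1}$.
\end{lemma}
\begin{proof}
Put $c=8k'$ and $X=N/Y$. By \eqref{jacobi} and the standard bound for Gauss sums of possibly imprimitive characters,
\[
g(k,q)=\sum_{m\bmod c}\widehat g(m)e(mq/c),\qquad\widehat g(m)\ll\gcd(m,k')^{1/2}c^{-1/2}.
\]
Poisson summation gives
\[
U_k=\sum_{m\in\mathbb Z}\widehat g(m)\int v_k\Big(\frac x{kY}\Big)e\Big(\frac{mx}c-\frac{kN}x\Big)dx.
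\]
Since $X\ge N^\eps$, integration by parts shows that only the terms with $-m\asymp cX/Q$ matter. For these, the second derivative test bounds the integral by $O(QX^{-1/2})$. Summing over $m$ gives $U_k\ll N^\eps(cX)^{1/2}$, and $cX\ll QN/Y^2$.
\end{proof}

\begin{lemma}\label{smallY}
If $Y\le N^{8/21}$ and $W\le YN^{-5/21}$, then
\[
\frac1{WQ}\sum_k|U_k|^2\ll N^{5/21+\eps}.
\]
\end{lemma}
\begin{proof}
Put $A=Y^2N^{-10/21}$ and $M=NY^{-2}$. The hypotheses give
\begin{equation}\label{sizes}
\tfrac14\le W\le A^{1/2},\qquad A/Y\le N^{-2/21},\qquad Q/A\le N^{5/21},\qquad M\ge N^{5/21}.
\end{equation}
Note also that $MA=N^{11/21}$.

\subsubsection*{Applying the $A$ process}
By \eqref{jacobi}, $g(k,\cdot)$ has period $8k$. Lemma \ref{Aprocess}, with $A_1=\lceil A\rceil\asymp A$ shifts, gives
\begin{equation}\label{firstA}
\frac{|U_k|^2}Q\ll N^{5/21}+\frac1A\Big|\sum_{1\le a<A}\Big(1-\frac a{A_1}\Big)\sum_qZ_{k,a}(q/k)\Big|,
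\end{equation}
where
\[
Z_{k,a}(x)=v_k\Big(\frac{x+8a}Y\Big)\overline{v_k\Big(\frac xY\Big)}\,e\Big(\frac{8aN}{x(x+8a)}\Big).
\]
We split the sum over $a$ into dyadic ranges $A'\le a<2A'$, with $1\le A'<A$. For each range write
\[
t=A'/A,\qquad X=MA'=tN^{11/21},\qquad L=X/Y=tN^{2/7}A^{-1/2}.
\]

\subsubsection*{Applying the $B$ process}
By Poisson summation,
\[
\sum_qZ_{k,a}(q/k)=k\sum_{h\in\mathbb Z}\int Z_{k,a}(x)e(lx)\,dx,\qquad l=kh.
\]
After the substitution $x=Y\xi$, the phase is
\[
X\Big(\frac{8a/A'}{\xi(\xi+8a/Y)}+\frac lL\,\xi\Big),
\]
and $X\ge N^{5/21}$. Unless $l\asymp L$, the integral is $O(Y(X+|l|Y)^{-J})$ for every fixed $J$, and these terms are negligible. For $l\asymp L$, Lemma \ref{stationary} evaluates it, with negligible error, as
\[
YX^{-1/2}\omega_k(l/L,a/A')\,e(\Psi(l,a)).
\]
Here $\omega_k$ has bounded derivatives, and $\Psi$ is the critical value of the phase. Substituting $x=(aN/l)^{1/3}\xi$ instead shows that
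\[
\Psi(l,a)=(Nal^2)^{1/3}\Theta(z),\qquad z=(a^2l/N)^{1/3}\asymp A'/Y,
\]
where $\Theta(z)$ is the critical value of $\xi+8/(\xi(\xi+8z))$ on $\xi>0$. The function $\Theta$ is analytic near $0$, with $\Theta(0)=3\cdot2^{1/3}$. By \eqref{sizes}, for fixed $i,j\ge0$,
\begin{equation}\label{monomial}
\partial_l^i\partial_a^j\Psi=\big(1+O(N^{-2/21})\big)\,\partial_l^i\partial_a^j\big(3(2Nal^2)^{1/3}\big).
\end{equation}

Define
\[
T=\sum_k\Big|\sum_{h:\,kh\asymp L}\ \sum_{\substack{A'\le a<2A'\\a<A}}\Big(1-\frac a{A_1}\Big)\omega_k\Big(\frac{kh}L,\frac a{A'}\Big)e(\Psi(kh,a))\Big|.
\]
The contribution of our dyadic range to the average of \eqref{firstA} over $k$ is
\[
\ll\frac{YT}{AX^{1/2}}=t^{3/2}N^{11/42}\frac T{LA'}.
\]
It therefore suffices to prove that
\begin{equation}\label{goal}
T\ll LA'\,t^{-3/2}N^{-1/42+\eps}.
\end{equation}
There are $O(L)$ pairs $(k,h)$, so $T\ll LA'$. We may thus assume that $t>N^{-1/63}$.

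\subsubsection*{Applying the third derivative test}
If $A\ge N^{2/9}$, the variable $a$ has size at least $tN^{2/9}$. If $A\le N^{4/63}$, the variable $h$ has size
\[
L/k\gg tN^{2/7}A^{-1}\ge tN^{2/9}.
\]
In either case we apply partial summation and \eqref{vdc}, with $j=3$, to this variable. By \eqref{monomial},
\[
\frac T{LA'}\ll(tN^{2/9})^{-1/2}X^{1/6}+X^{-1/6}\ll t^{-1/3}N^{-1/42},
\]
which proves \eqref{goal}.

\subsubsection*{Applying the $A$ process again}
There remains the range $N^{4/63}<A<N^{2/9}$, in which $A'$ and $L$ both exceed $N^{1/21}$. We take absolute values over $k$ and $h$, and remove the weights by partial summation in $a$. Each integer $l\asymp L$ arises from $O(N^\eps)$ pairs $(k,h)$. Hence $T\ll N^\eps T_1$, where
\[
T_1=\sum_{l\asymp L}\Big|\sum_{a\in I}e(\Psi(l,a))\Big|
\]
for some interval $I\subset[A',2A')$ that does not depend on $l$.

Let $P=\max(A',L)$, $K=\min(A',L)$ and $D=\lceil P^2/M\rceil$. Then
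\begin{equation}\label{lower}
D\ge L^2/M=t^2N^{1/21}>1,\qquad P^2K\ge L^2A'=t^3N^{4/7}.
\end{equation}
In particular $D\asymp P^2/M$. Moreover
\begin{equation}\label{shortshift}
\frac D{A'}\ll\max\Big(\frac{N^{1/21}}A,\frac{A^2}{N^{11/21}}\Big)\le N^{-1/63}.
\end{equation}
Cauchy's inequality and Lemma \ref{Aprocess} give
\[
T_1^2\ll\frac{(LA')^2}D+\frac{LA'}D\sum_{1\le d<D}\Big|\sum_{l\asymp L}\ \sum_{a,\,a+d\in I}e\big(\Psi(l,a+d)-\Psi(l,a)\big)\Big|.
\]
By \eqref{monomial} and \eqref{shortshift}, each derivative of the last phase agrees, up to a factor $1+O(N^{-1/63})$, with that of
\[
2^{1/3}dM\,(l/L)^{2/3}(a/A')^{-2/3}.
\]
We may therefore apply Proposition \ref{double}, taking $x$ to be the longer of the two variables and $\lambda=2^{1/3}dM/P^2\asymp d/D$. Summing over $d$ and using \eqref{lower}, we find that
\[
\frac{T_1^2}{(LA')^2}\ll\frac1D+N^\eps(P^2K)^{-1/12}\ll t^{-2}N^{-1/21+\eps}.
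\]
This proves \eqref{goal}, and with it the lemma.
\end{proof}

\subsection{Completion of the proof}
Fix a real even Schwartz function $\psi$ such that $\widehat\psi$ equals one on $[-1,1]$ and vanishes outside $[-2,2]$. Put
\[
f(x)=\int_x^\infty\psi(u)\,du,\qquad\Sigma(Y)=\sum_{n\ge1}F(n)f\Big(\frac{n-N}Y\Big).
\]
Let $Y_0=N^{5/42}$, and let $Y_1$ be the largest number $2^jY_0$ not exceeding $N^{1-\eps}$. Since $F(n)\ll n^{1/2+\eps}$,
\begin{equation}\label{unsmooth}
\sum_{n\le N}F(n)=\Sigma(Y_0)+O(N^{13/21+\eps}).
\end{equation}

The main terms come from $\Sigma(Y_1)$. The series $\sum F(n)n^{-s}$ continues meromorphically to $\Re s\ge1/2$, with polynomial growth in vertical strips. For $r_3$ it is an Epstein zeta-function, whose only pole is at $3/2$, with residue $2\pi$. For $H$, by Shintani \cite{Shi}, its only poles are simple ones at $3/2$ and $1$, with residues $\pi/12$ and $-1/4$. The Mellin transform of $f((x-N)/Y_1)$ is
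\[
\frac1s\int_{-N/Y_1}^\infty\psi(u)(N+Y_1u)^s\,du.
\]
For $1/2\le\Re s\le2$ this is $O(N^{\Re s}(N/(Y_1|s|))^J)$ for each fixed $J\ge1$. At $s=1$ and $s=3/2$ it equals $N^s/s+O(1)$, because $\psi$ has integral one and all its higher moments vanish. Moving the contour to $\Re s=1/2$ shows that $\Sigma(Y_1)$ equals the main terms of \eqref{class} or \eqref{sphere}, with error $O(N^{1/2+O(\eps)})$.

By \eqref{unsmooth}, it remains to prove that
\[
\Sigma(Y)-\Sigma(2Y)\ll N^{13/21+\eps},\qquad Y_0\le Y<Y_1.
\]
The function $f(x)-f(x/2)$ is a Schwartz function whose Fourier transform is supported in $1/2\le|\xi|\le2$. The same holds for its product with any power of $x$. We insert Lemma \ref{singular} and expand $\sqrt n$ about $N$ to a large fixed order. Since $Y/N\le N^{-\eps}$, the remainder is negligible. So it is enough to show, for each fixed Schwartz function $\Phi$ with this Fourier support, that
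\begin{equation}\label{last}
\sum_Q|E_Q|\ll N^{5/42+\eps},\qquad E_Q:=\sum_{n\ge1}\mathfrak S_Q(n)\Phi\Big(\frac{n-N}Y\Big).
\end{equation}

Lemma \ref{singular} gives $E_Q\ll(NQ)^\eps YQ^{-1/2}$. This disposes of all $Q>Y^2N^{-5/21}$.

For the remaining $O(\log N)$ values of $Q$, we may extend the sum to all $n\in\mathbb Z$ with negligible error. Poisson summation then gives
\[
E_Q=Y\sum_qw(q/Q)q^{-3/2}\sum_{k\in\mathbb Z}g(k,q)\,\widehat\Phi\Big(\frac{Yk}q\Big)e\Big(-\frac{kN}q\Big)+O(1).
\]
Put $W=Q/Y$, so that $W\le YN^{-5/21}$. Only $W/4\le|k|\le4W$ contribute, so we may assume that $W\ge1/4$. The terms with $k>0$ sum to $W^{-1}Q^{-1/2}\sum_kU_k$, where $U_k$ is given by \eqref{Udef} with
\[
v_k(\xi)=w(k\xi/W)(k\xi/W)^{-3/2}\,\widehat\Phi(1/\xi).
\]
The terms with $k<0$ have the same form after conjugation.

If $Y\ge N^{8/21}$, Lemma \ref{largeY} gives $E_Q\ll N^{1/2+\eps}Y^{-1}+1\ll N^{5/42+\eps}$. If $Y<N^{8/21}$, the same bound follows from Cauchy's inequality and Lemma \ref{smallY}. This proves \eqref{last}, and Theorem \ref{main} follows. \qed

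\section{Conclusion and future work}
Theorem \ref{main} closes almost a quarter of the gap between $21/32$ and the conjectured exponent $1/2$. The conjecture itself remains out of reach of this method. Even the single term $k=1$ of \eqref{typical} is essentially the sum $\sum e(N/q)$ of the divisor problem, for which \eqref{lindelof} is not known to give square-root cancellation.

Two kinds of cancellation have gone unused. The first differencing in Lemma \ref{smallY} discards the Jacobi symbol, and the last step treats each shift $d$ separately. Exploiting either could lower the exponent. On the other hand, Lemma \ref{smallY} needs only that $g(k,\cdot)$ is bounded and has period $8k$. It may therefore also be of use for Siegel's mean value formula for indefinite forms, and for the Eisenstein part of the lattice point count in any rational ellipsoid.

\begin{thebibliography}{CGZZ26}

\bibitem[Alp26]{Alp} L. Alp\"oge, Note announcing proofs of the Riemann Hypothesis and of GRH for Dirichlet $L$-functions, 20 November 2026, \url{https://alpo.ge/remark.pdf}. See also Lean FRO and Mathlib Initiative, \emph{Lean verification of the Riemann Hypothesis}, Lean community blog, 21 November 2026.

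\bibitem[Bat51]{Bat} P. T. Bateman, On the representations of a number as the sum of three squares, \emph{Trans. Amer. Math. Soc.} 71 (1951), 70--101.

\bibitem[BI86]{BI} E. Bombieri and H. Iwaniec, On the order of $\zeta(1/2+it)$, \emph{Ann. Scuola Norm. Sup. Pisa} 13 (1986), 449--472.

\bibitem[Bou17]{Bou} J. Bourgain, Decoupling, exponential sums and the Riemann zeta function, \emph{J. Amer. Math. Soc.} 30 (2017), 205--224.

\bibitem[BDG16]{BDG} J. Bourgain, C. Demeter and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, \emph{Ann. of Math.} 184 (2016), 633--682.

\bibitem[CGZZ26]{CGZZ} X. Cen, X. Gao, C. Zhang and J. Zhang, A new bound for the Gauss circle problem, arXiv:2610.21730.

\bibitem[CC12]{CC} F. Chamizo and E. Crist\'obal, The sphere problem and the $L$-functions, \emph{Acta Math. Hungar.} 135 (2012), 97--115.

\bibitem[CI95]{CI95} F. Chamizo and H. Iwaniec, On the sphere problem, \emph{Rev. Mat. Iberoamericana} 11 (1995), 417--429.

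\bibitem[CI98]{CI98} F. Chamizo and H. Iwaniec, On the Gauss mean-value formula for class number, \emph{Nagoya Math. J.} 151 (1998), 199--208.

\bibitem[Che63]{Chen} J.-R. Chen, Improvement on the asymptotic formulas for the number of lattice points in a region of three dimensions (II), \emph{Sci. Sinica} 12 (1963), 751--764.

\bibitem[DGW20]{DGW} C. Demeter, L. Guth and H. Wang, Small cap decouplings, with an appendix by D. R. Heath-Brown, \emph{Geom. Funct. Anal.} 30 (2020), 989--1062.

\bibitem[GK91]{GK} S. W. Graham and G. Kolesnik, \emph{Van der Corput's Method of Exponential Sums}, Cambridge University Press, 1991.

\bibitem[GLYZ21]{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, A short proof of $\ell^2$ decoupling for the moment curve, \emph{Amer. J. Math.} 143 (2021), 1983--1998.

\bibitem[HB78]{HB78} D. R. Heath-Brown, Hybrid bounds for Dirichlet $L$-functions, \emph{Invent. Math.} 47 (1978), 149--170.

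\bibitem[HB99]{HB99} D. R. Heath-Brown, Lattice points in the sphere, in \emph{Number Theory in Progress}, Vol.~2, de Gruyter, 1999, 883--892.

\bibitem[HB17]{HB17} D. R. Heath-Brown, A new $k$th derivative estimate for exponential sums via Vinogradov's mean value, \emph{Proc. Steklov Inst. Math.} 296 (2017), 88--103.

\bibitem[KPY19]{KPY} E. M. K\i ral, I. Petrow and M. P. Young, Oscillatory integrals with uniformity in parameters, \emph{J. Th\'eor. Nombres Bordeaux} 31 (2019), 145--159.

\bibitem[PY23]{PY} D. Patel and A. Yang, An explicit sub-Weyl bound for $\zeta(1/2+it)$, arXiv preprint, 2023.

\bibitem[RS02]{RS} O. Robert and P. Sargos, A fourth derivative test for exponential sums, \emph{Compositio Math.} 130 (2002), 275--292.

\bibitem[Shi75]{Shi} T. Shintani, On zeta-functions associated with the vector space of quadratic forms, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 22 (1975), 25--65.

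\bibitem[Vin63]{Vin} I. M. Vinogradov, On the number of integer points in a sphere, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 27 (1963), 957--968.

\bibitem[Zag77]{Zag} D. Zagier, Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields, in \emph{Modular Functions of One Variable VI}, Lecture Notes in Math. 627, Springer, 1977, 105--169.

\end{thebibliography}

\end{document}
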